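\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mP}{\mathcal P}
\newcommand{\mR}{\mathcal R}
\newcommand{\Or}{\mathsf O}
\newcommand{\EO}{\mathsf{EO}}
\newcommand{\Bst}{B^{\mathrm{st}}}

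\begin{document}

\title[Relations between Hatcher--Wagoner families]{Relations between Hatcher--Wagoner families and a presentation of the smooth mapping class group of the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every pseudo-isotopy of a closed simply connected 4-manifold $X$ is generated by a loop of 2-spheres in $X\#^kS^2\times S^2$. We find all the relations between these loops. They are of three kinds: cancelling an eye, sliding one sphere over another and correcting by the barbell monodromy of an exchange point, and twisting by a barbell whose cuffs are parallel to two of the spheres. This gives a presentation of the group of pseudo-isotopies of $X$ up to isotopy, and in particular a presentation of $\pi_0\Diff^+(S^4)$. It also determines the kernel of Gay's homomorphism, and reduces the invariance of a homomorphism on loops of spheres under arbitrary 2-parameter families of functions to three explicit checks.
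\end{abstract}

\maketitle

\section{Introduction}

This paper is about the relations between Hatcher--Wagoner families in dimension four. Let $X$ be a closed simply connected smooth 4-manifold and let $\mP(X)$ be its group of pseudo-isotopies. In higher dimensions Cerf proved that this group is connected \cite{Ce}. In dimension four it need not be \cite{Ru}. For the 4-sphere, where $\pi_0\mP(S^4)\cong\pi_0\Diff^+(S^4)$, see \cite{GGH, KPT}. What survives of Cerf's method is a set of generators. By \cite{HW}, every pseudo-isotopy of $X$ comes from a nested eye family with critical points of index 2 and 3, and such a family is recorded by the loop of attaching spheres of its 3-handles. Thus there is a surjective homomorphism
\[
\Phi:\Lambda=\colim_k\pi_1\Emb(\sqcup_kS^2,\,X\#^kS^2\times S^2\setminus\{pt\})\longrightarrow\pi_0\mP(X).
\]

For $X=S^4$ this homomorphism is due to Gay \cite{Gay}. He showed that the light bulb loops lie in its kernel, and remarked that the kernel could be much larger. Versions for other 4-manifolds were given by Krannich and Kupers \cite{KK} and by Gabai \cite{Ga2}. Gabai, Gay and Hartman \cite{GGH} found a complete list of moves relating the finger-Whitney systems of \emph{homotopic} loops. As they explain, this does not describe when two loops give the same pseudo-isotopy, since the two families are then only known to be joined by a 2-parameter family with critical points of all indices. Gabai and Hartman \cite{GH} worked out examples of such 2-parameter families and found two kinds of relation in them. One cancels an eye. The other is built from families of handle slides and exchange points, whose monodromy is a barbell diffeomorphism.

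We prove that these two relations, together with one more, generate all relations. The additional one replaces a loop by its image under a barbell diffeomorphism whose cuffs are parallel to two of the attaching spheres. The three relations are stated in Definition \ref{D: relations}, and Theorem \ref{T: main} says that the quotient of $\Lambda$ by them is isomorphic to $\pi_0\mP(X)$, for every closed simply connected $X$. For the 4-sphere this is a presentation of the smooth mapping class group (Corollary \ref{C: S4}). We do not compute that group, and we do not know whether the third relation follows from the first two.

The proof does not simplify 2-parameter families of functions. In \S4 we show that the three relations make a loop of spheres equivalent to its conjugate by any element of the stable mapping class group of $\#^kS^2\times S^2$, which is an orthogonal group. A loop in the kernel of $\Phi$ comes from a loop of diffeomorphisms of $X\#^kS^2\times S^2$. In \S5 we determine such loops modulo conjugation, using the theorem of Galatius and Randal-Williams on stable moduli spaces \cite{GRW}, which holds in dimension four, and the hermitian K-theory of the integers \cite{CDH}. In \S6 we combine the two. Studying $\Phi$ through restriction fibrations and the theorems of Kreck and Quinn follows \cite{KK}. The idea of reaching diffeomorphisms of a disc through the stable homology of $B\Diff_\partial$ of a punctured $\#^kS^n\times S^n$ comes from high dimensions, where it is due to Weiss and Kupers; see \cite{Ku, KRW}.

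\section{Preliminaries}

We begin by fixing models. Throughout, $X$ is a closed, connected, simply connected, oriented smooth 4-manifold and $H=H_2(X;\BZ)$.

\begin{notation}
Let $X_0$ be the complement of an open ball in $X$. Let $n,s\in S^2$ be the two poles, and let $N_k$ be the boundary connected sum of $k$ copies of $S^2\times S^2$, each punctured at $(s,s)$. Put
\[
X_k=X_0\,\natural\,N_k,\qquad \mD_k=\Diff_\partial(X_k).
\]
Extension by the identity gives $\mD_k\subset\mD_{k+1}$ and $\Diff_\partial(N_k)\subset\mD_k$. The subgroups $\Diff_\partial(N_k)$ and $\mD_0$ commute.

The $i$-th summand contains the \emph{standard spheres} $R_i=\{n\}\times S^2$ and $G_i=S^2\times\{n\}$. Write $\mR=\cup R_i$ and $\mG=\cup G_i$. These spheres are a basis of $H_k:=H_2(N_k)$, with $R_i\cdot G_j=\delta_{ij}$. Let $\Or$ be the union of the isometry groups of the $H_k$. Its commutator subgroup $\EO$ is perfect \cite{HO}.

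Let $\Lambda_k=\pi_1(\Emb(\sqcup_kS^2,\operatorname{int}X_k),\mR)$. Adding the constant sphere $R_{k+1}$ gives $\Lambda_k\to\Lambda_{k+1}$, and $\Lambda=\colim\Lambda_k$.
\end{notation}

Let $\mP(X_0)\subset\mP(X)$ consist of the pseudo-isotopies that are the identity on $D^4\times I$, where $D^4$ is the deleted ball.

\begin{lemma}\label{L: puncture}
The map $\pi_0\mP(X_0)\to\pi_0\mP(X)$ is an isomorphism.
\end{lemma}
\begin{proof}
Restriction to $D^4\times I$ is a fibration with fiber $\mP(X_0)$. Its base is homotopy equivalent to the space of embedded arcs in $X\times I$ that start at a given point of the bottom and end anywhere on the top. Normal framings contribute nothing, as they are free at the top. The space of all such paths is contractible, and a generic family of arcs in a 5-manifold with at most two parameters consists of embeddings. So the base is simply connected.
\end{proof}

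We use this lemma to identify the two groups.

\begin{construction}\label{Con: Phi}
Let $V^-$ be the cobordism from $X_0$ to $X_k$ made of $k$ trivial 2-handles with belt spheres $\mG$. Let $V^+$ be the cobordism from $X_k$ to $X_0$ made of 3-handles attached along $\mR$. Cancelling the handles identifies
\[
V^-\cup(X_k\times I)\cup V^+\cong X_0\times I .
\]
Given a loop $\alpha$ in $\Lambda_k$, extend it to an ambient isotopy $\varphi_t\in\mD_k$ with $\varphi_0=\id$ and with $\varphi_1$ equal to the identity near $\mR$. Let $F_\varphi\in\mP(X_0)$ be the identity on $V^-$, the track $(x,t)\mapsto(\varphi_t(x),t)$ on $X_k\times I$, and the extension of $\varphi_1\times\id$ by the identity of the 3-handles on $V^+$. Set $\Phi(\alpha)=[F_\varphi]$.
\end{construction}

Equivalently, $\Phi(\alpha)$ is the monodromy of the loop of cobordisms obtained by attaching the 3-handles along $\alpha(t)$. It is a well defined homomorphism, compatible with stabilization; see \cite[\S2]{Gay} and \cite[\S2]{GH}. We order concatenation of loops so that it corresponds to composition of isotopies. The resulting map $\Phi:\Lambda\to\pi_0\mP(X)$ is onto because $X$ is simply connected \cite{HW}; see also \cite[\S4]{Qu} and \cite[\S2]{GH}.

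\begin{definition}
An isotopy $\varphi_t\in\mD_k$ is \emph{adapted} if $\varphi_0=\id$ and $\varphi_1\in\mD_0$. Homotopy classes of adapted isotopies form the group $L_k=\pi_1(\mD_k,\mD_0)$ under pointwise composition. Put
\[
L=\colim L_k,\qquad \Pi=\colim\pi_1\mD_k .
\]
Let $j:\Pi\to L$ be the natural map, and let $r:L\to\Lambda$ be restriction to $\mR$.
\end{definition}

Note that for adapted $\varphi$, the pseudo-isotopy $F_\varphi$ ends at $\varphi_1\in\mD_0$.

\begin{lemma}\label{L: adapted}
The homomorphism $r:L_k\to\Lambda_k$ is onto.
\end{lemma}
\begin{proof}
Extend a given loop to $\varphi_t$ as in Construction \ref{Con: Phi}. We may append any isotopy that fixes $\mR$ pointwise. The families $\varphi_1(\mG)$ and $\mG$ are homotopic, agree near $\mR$, and are both geometrically dual to the framed spheres $\mR$. As $X_k$ is simply connected, the light bulb theorem \cite[Theorem 10.1]{Ga1} gives an isotopy from one to the other that fixes a neighborhood of $\mR$. By Smale's theorem on $\Diff_\partial(D^2)$ and since $\pi_2SO(2)=0$, we may then assume that $\varphi_1$ is the identity on a neighborhood of $\mR\cup\mG$. This neighborhood consists of $k$ disjoint punctured copies of $S^2\times S^2$.

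Join them to $\partial X_k$ by $k$ standard arcs in $N_k$. Their complement is simply connected, so we can arrange that $\varphi_1$ fixes the arcs. It may still change the normal framing of an arc by the generator of $\pi_1SO(3)$. A full rotation of the first factor of the corresponding $S^2\times S^2$ about the poles, damped out in a collar, fixes $\mR$ pointwise and corrects this framing. Now $\varphi_1$ is the identity on a neighborhood of the spheres, the arcs and the boundary, and a last isotopy pushes its support off $N_k$.
\end{proof}

We need the stable mapping class groups. Part (1) below is due to Wall \cite{Wa}. Part (2) is due to Kreck \cite{Kr1} and Quinn \cite{Qu}, with the proof completed in \cite{Ga2, GGHKP}. For the form relative to the boundary see \cite[Theorem B]{KK} and \cite[Theorem B]{OP}.

\begin{theorem}\label{T: stable mcg}
\begin{enumerate}
\item Every isometry of $H_k$ is induced by an element of $\Diff_\partial(N_k)$.
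\item An element of $\mD_k$ that acts trivially on $H_2(X_k)$ is isotopic to the identity in $\mD_l$ for some $l\geq k$.
\end{enumerate}
\end{theorem}

Taking $X=S^4$ gives $\colim\pi_0\Diff_\partial(N_k)=\Or$. Since $\Diff_\partial(N_k)$ commutes with $\mD_0$, conjugation defines actions of $\Or$ on $\Pi$ and $L$, and $j$ is equivariant. We write $g\cdot x$ for these actions.

\begin{remark}\label{R: support}
If $x\in L_m$ and $g\in\Or$ is the identity on $H_m$, then $g\cdot x=x$. Indeed $g$ is induced by a diffeomorphism supported in the later summands.
\end{remark}

\section{Three relations between loops of spheres.}

Let $S,S'$ be standard spheres in different summands of $N_k$. Take parallel copies of them as cuffs, and join the cuffs by a bar in $N_k$ that misses $\mR\cup\mG$. Let $\beta(S,S')\in\Diff_\partial(N_k)$ be the associated barbell diffeomorphism \cite{BG}. We orient the barbell so that it acts on homology by
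\begin{equation}\label{E: barbell}
v\longmapsto v+(v\cdot S)\,S'-(v\cdot S')\,S .
\end{equation}
It fixes pointwise every standard sphere other than the duals of $S$ and $S'$. If $T,T^*$ are the standard spheres of a third summand, then \eqref{E: barbell} is, up to inversion, the commutator of the isometries induced by $\beta(S,T)$ and $\beta(T^*,S')$. So it lies in $\EO$.

\begin{definition}\label{D: relations}
Let $\alpha(t)=(R_1(t),\dots,R_k(t))$ be a loop based at $\mR$. Each of the following produces a new loop $\alpha'$.
\begin{enumerate}
\item \emph{Cancellation.} Suppose that, for all $t$, the sphere $R_k(t)$ meets $G_k$ transversely in one point and the other $R_i(t)$ miss $G_k$. Surgery on $G_k$ turns $X_k$ into $X_{k-1}$. Let $\alpha'$ be the loop $(R_1(t),\dots,R_{k-1}(t))$ in $X_{k-1}$.
\item \emph{Exchange.} Let $\beta=\beta(R_j,G_i)$ with $i\neq j$, and let $\varphi_t$ be an adapted isotopy extending $\alpha$. Let $\alpha'(t)=\beta\varphi_t\beta^{-1}|_{\mR}$.
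\item \emph{Twist.} Let $\beta=\beta(R_i,R_j)$ with $i\neq j$. Let $\alpha'(t)=\beta\circ\alpha(t)$.
\end{enumerate}
Let $Q$ be the quotient of $\Lambda$ by the normal subgroup generated by all the elements $\alpha^{-1}\alpha'$.
\end{definition}

\begin{remark}
In (2), the sphere $\beta^{-1}(R_i)$ is $R_i$ tubed to a parallel copy of $R_j$. So $\alpha'$ is obtained by sliding $R_i(t)$ over $R_j(t)$ for every $t$, and then applying $\beta$ to restore the base point. This is the relation constructed from handle slides and exchange points in \cite[\S4]{GH}. Cancellation is the relation used in \cite[\S5]{GH}, and repeating it kills every light bulb loop. In (3) we have $\beta^{-1}|_\mR=\id$, so again $\alpha'(t)=\beta\varphi_t\beta^{-1}|_\mR$. Since these are relations in a group, each may be applied to one factor of a concatenation.
\end{remark}

\begin{theorem}\label{T: main}
For every closed simply connected smooth 4-manifold $X$, the homomorphism $\Phi$ induces an isomorphism
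\[
Q\xrightarrow{\ \cong\ }\pi_0\mP(X).
\]
Moreover, the kernel of $\Phi$ is central in $\Lambda$.
\end{theorem}

The proof is completed in \S6. We first record two consequences.

\begin{corollary}\label{C: S4}
The group $\pi_0\Diff^+(S^4)$ is the quotient of
\[
\colim_k\pi_1\Emb(\sqcup_kS^2,\,\#^kS^2\times S^2\setminus\{pt\})
\]
by the cancellation, exchange and twist relations.
\end{corollary}
\begin{proof}
By \cite{Ce} and \cite{KM} we have $\pi_0\Diff_\partial(D^5)\cong\Theta_6=0$. Also every element of $\Diff_\partial(D^4)$ is pseudo-isotopic to the identity, as $\Theta_5=0$. Hence $\pi_0\mP(D^4)\cong\pi_0\Diff_\partial(D^4)\cong\pi_0\Diff^+(S^4)$.
\end{proof}

\begin{corollary}
A homomorphism defined on $\Lambda$ is an invariant of pseudo-isotopies of $X$ if and only if it is unchanged by cancellation, exchange and twist. Every homomorphism defined on $\pi_0\mP(X)$ arises in this way.\qed
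\end{corollary}

That the first relation holds in $\pi_0\mP(X)$ is standard.

\begin{lemma}\label{L: cancel}
Cancellation does not change $\Phi$.
\end{lemma}
\begin{proof}
For $i<k$ the sphere $R_i(t)$ misses the belt sphere $G_k$. So the first $k-1$ of the 3-handles can be attached before the $k$-th 2-handle. The loop of cobordisms of $\alpha$ is therefore the loop of cobordisms of $\alpha'$ with a 2-handle and a 3-handle added on top. These two handles are in cancelling position for all $t$. By the uniqueness of cancellation \cite{Ce, HW}, they add a family of collars, which does not change the monodromy.
\end{proof}

\section{Barbells and the orthogonal group.}

Let $\Psi:L\to Q$ be the composite of $r$ with the quotient map. In this section we show that $\Psi$ is invariant under all of $\Or$. Let $P\subset\Or$ be the subgroup generated by the barbells $\beta(R_j,G_i)$ and $\beta(R_i,R_j)$. The exchange and twist relations say that
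\begin{equation}\label{E: P}
\Psi(p\cdot x)=\Psi(x)\qquad\text{for all }p\in P,\ x\in L .
\end{equation}
The group $P$ preserves the span of the $R_i$, so it is far from all of $\Or$. Cancellation makes up the difference.

\begin{lemma}\label{L: new eye}
Let $x\in L_n$, and let $S$ be a standard sphere in $N_n$. Then $\Psi(\beta(S,G_{n+1})\cdot x)=\Psi(x)$.
\end{lemma}
\begin{proof}
Write $\beta=\beta(S,G_{n+1})$ and $x=[\varphi]$. Both $\beta$ and $\varphi_t$ are the identity near $G_{n+1}$, and hence so is $\beta\varphi_t\beta^{-1}$. So the last eye of $r(\beta\cdot x)$ can be cancelled. The result is the restriction of $\bar\beta\varphi_t\bar\beta^{-1}$, where $\bar\beta\in\Diff_\partial(N_n)$ is induced by $\beta$ on the surgered manifold. One cuff of $\bar\beta$ is null-homologous, so $\bar\beta$ acts trivially on homology. Thus $\bar\beta\cdot x=x$ in $L$.
\end{proof}

\begin{definition}
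An isometric embedding $\iota:H_m\to H_n$ is \emph{generic} if the map $H_m\to\BZ^n$ given by $v\mapsto(\iota(v)\cdot R_i)_i$ is split injective.
\end{definition}

\begin{lemma}\label{L: transitive}
If $\iota,\iota':H_m\to H_n$ are generic, then $\iota'=p\iota$ for some $p\in P$.
\end{lemma}
\begin{proof}
Increase $n$ so that $n>2m$. Write elements of $H_n$ as $\sum a_iR_i+\sum b_iG_i$. By \eqref{E: barbell}, the barbells $\beta(R_j,G_i)$ act on the vector $b$ by the elementary matrices. These generate $SL_n(\BZ)$, which is transitive on split injections $\BZ^{2m}\to\BZ^n$. So for a basis $v_1,\dots,v_{2m}$ of $H_m$ we may assume that
\[
\iota(v_l)=G_l+\sum_iA_{il}R_i,\qquad\iota'(v_l)=G_l+\sum_iA'_{il}R_i .
\]
Both maps are isometric, so $A_{il}+A_{li}=v_i\cdot v_l=A'_{il}+A'_{li}$ for $i,l\leq2m$. Hence $A'-A$ consists of the first $2m$ columns of a skew-symmetric $n\times n$ matrix $M$. The barbells $\beta(R_i,R_j)$ generate all the maps $(a,b)\mapsto(a+Mb,b)$ with $M$ skew-symmetric.
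\end{proof}

\begin{proposition}\label{P: invariance}
For all $g\in\Or$ and $x\in L$ we have $\Psi(g\cdot x)=\Psi(x)$.
\end{proposition}
\begin{proof}
Let $x\in L_m$, and let $g$ be an isometry of $H_n$ with $n\geq m$. List the standard spheres of $N_n$ as $S_1,\dots,S_{2n}$, and put
\[
h=\beta(S_{2n},G_{3n})\cdots\beta(S_2,G_{n+2})\,\beta(S_1,G_{n+1})\,g .
\]
Applying Lemma \ref{L: new eye} once for each factor gives $\Psi(h\cdot x)=\Psi(g\cdot x)$. For $v\in H_m$ we have
\[
h(v)=g(v)+\sum_a(g(v)\cdot S_a)\,G_{n+a},
\]
so $h|_{H_m}$ is generic. Construct $h'$ in the same way from the identity in place of $g$. By Lemma \ref{L: transitive}, there is a $p\in P$ such that $h'$ and $ph$ agree on $H_m$. Then $h'\cdot x=ph\cdot x$ by Remark \ref{R: support}. By \eqref{E: P},
\[
\Psi(x)=\Psi(h'\cdot x)=\Psi(h\cdot x)=\Psi(g\cdot x).\qedhere
\]
\end{proof}

\section{Loops of diffeomorphisms and bordism.}

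We now study the group $\Pi$. A loop $\gamma\in\pi_1\mD_k$ is an adapted isotopy that ends at the identity, so $F_\gamma$ lies in $\Diff_\partial(X_0\times I)$. We first show that $F_\gamma$ is determined by a bordism class. We then describe the loops whose bordism class vanishes, modulo conjugation.

\subsection{A bordism invariant.}
Let $w:H\to\BZ/2$ be given by $w_2(X)$. Let $\Bst$ be the homotopy pullback of
\[
BSO\xrightarrow{\ w_2\ }K(\BZ/2,2)\xleftarrow{\ w\ }K(H,2),
\]
and let $\theta:B\to BO(4)$ be defined in the same way using $BSO(4)$. Both spaces are simply connected, with $\pi_2=H$ and $\pi_3=0$. Let $\Omega_6$ be the bordism group of 6-manifolds with a $\Bst$-structure. On a simply connected oriented manifold $M$, such a structure is the same as a homomorphism $c:H_2(M)\to H$ with $w\circ c=w_2(M)$.

\begin{definition}
For $\gamma\in\pi_1\mD_k$, let $E_\gamma\to S^2$ be the bundle with fiber $X\#^kS^2\times S^2$ and clutching function $\gamma$. The center of the deleted ball gives a section $\sigma$ with trivial normal bundle, and $H_2(E_\gamma)=H\oplus H_k\oplus\BZ\sigma$. Let $c$ be the projection to $H$, and put $\mu(\gamma)=[E_\gamma,c]\in\Omega_6$.
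\end{definition}

This is a homomorphism, and it is unchanged by conjugation by $\Diff_\partial(N_k)$. It is also unchanged by stabilization, since $S^2\times S^2$ bounds $S^2\times D^3$. So it is defined on the coinvariants $\Pi_\EO$.

We use the following case of Kreck's theorem \cite[\S7]{Kr2}; the closed case is Theorem D there. Let $M_0,M_1$ be compact 6-manifolds with the same Euler characteristic and with 3-connected normal structures in a simply connected fibration over $BO$. Let $f:\partial M_0\to\partial M_1$ be a diffeomorphism compatible with the structures. If $M_0\cup_fM_1$ is null-bordant, then $f$ extends to a diffeomorphism $M_0\to M_1$.

\begin{lemma}\label{L: Kreck}
The diffeomorphism $F_\gamma$ is isotopic to the identity relative to $\partial(X_0\times I)$ if and only if $\mu(\gamma)=0$.
\end{lemma}
\begin{proof}
Regard $I$ as an arc in $\partial D^2$. For $F\in\Diff_\partial(X_0\times I)$, let $f$ be its extension by the identity to $\partial(X_0\times D^2)$, and put
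\[
M_F=(X_0\times D^2)\cup_f(X_0\times D^2).
\]
Then $H_2(M_F)=H$, and we give $M_F$ the structure $c=\id$.

We claim that $[M_{F_\gamma}]=\mu(\gamma)$. In this paragraph fill in the deleted ball everywhere, and write $\hat X_k$ for $X\#^kS^2\times S^2$. The manifold $E_\gamma$ is the mapping torus of the track of $\gamma$ on $\hat X_k\times I$, capped off by two copies of $\hat X_k\times D^2$. Attach $V^-\times D^2$ and $V^+\times D^2$ to $E_\gamma\times I$ along these copies. The new boundary is the mapping torus of $F_\gamma$ on $X\times I$, capped off by two copies of $X\times D^2$. Surgery on $\sigma$ turns it into $M_{F_\gamma}$. The whole bordism is simply connected, and its second homology is the quotient of $H_2(E_\gamma)$ by $H_k\oplus\BZ\sigma$. So $c$ extends over it, which proves the claim.

If $F_\gamma$ is isotopic to the identity, then $M_{F_\gamma}$ bounds $X_0\times D^3$ and $\mu(\gamma)=0$. Conversely, suppose that $\mu(\gamma)=0$. The map $X_0\times D^2\to\Bst$ is 3-connected, so by Kreck's theorem $f$ extends over $X_0\times D^2$. This says that $F_\gamma$ is pseudo-isotopic to the identity relative to the boundary. Since $X_0\times I$ is simply connected and 5-dimensional, $F_\gamma$ is isotopic to the identity by Cerf's theorem \cite{Ce}.
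\end{proof}

\begin{corollary}\label{C: sound}
If $g\in\EO$ and $x\in L$, then $\Phi r(g\cdot x)=\Phi r(x)$. In particular, exchange and twist do not change $\Phi$.
\end{corollary}
\begin{proof}
Let $x=[\varphi]$. Every $g\in\Diff_\partial(N_l)$ commutes with $\varphi_1$, so $t\mapsto\varphi_t^{-1}g\varphi_tg^{-1}$ is a loop. Its class $d(g)\in\Pi$ satisfies
\[
j(d(g))=x^{-1}(g\cdot x),\qquad d(gh)=d(g)+g\cdot d(h).
\]
Hence $\mu\circ d$ is a homomorphism from $\Or$ to the abelian group $\Omega_6$, and so it vanishes on $\EO$. By Lemma \ref{L: Kreck}, $\Phi rj(d(g))=1$ for $g\in\EO$.
\end{proof}

\subsection{Two special kinds of loop.}

\begin{construction}[The rotation loop]\label{Con: rho}
Rotate both factors of $S^2\times S^2$ once about their poles. At $(s,s)$ the derivative is a null-homotopic loop in $SO(4)$. So the rotation can be damped out near the puncture to give a loop $\rho\in\pi_1\Diff_\partial(N_1)$. It preserves $R_1$ as a set. Hence the only eye of $rj(\rho)$ can be cancelled, and $\Psi j(\rho)=1$.
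\end{construction}

\begin{lemma}\label{L: chi}
For $X=S^4$, the class of $\rho$ in $\Pi_\EO$ is nonzero.
\end{lemma}
\begin{proof}
Here $E_\gamma$ is spin. Identify the second cohomology of the fiber with the classes on $E_\gamma$ that vanish on $\sigma$, and put
\[
\kappa_\gamma(u,v)=\langle u^2v,[E_\gamma]\rangle\bmod2 .
\]
This is bilinear in $u,v$ and additive in $\gamma$. It is symmetric because $u^2v+uv^2=Sq^2(uv)=0$. Let $u_i,v_i$ be Poincar\'e dual in the fiber to $R_i,G_i$, and define
\[
\chi(\gamma)=\sum_i\kappa_\gamma(u_i,v_i).
\]
Every isometry preserves the quadratic polynomial $\sum u_iv_i$, which is half the square of a homology class. So it changes the tensor $\sum u_i\otimes v_i$ by a sum of tensors $u\otimes v-v\otimes u$, and these pair to zero with $\kappa_\gamma$. Thus $\chi:\Pi\to\BZ/2$ is $\Or$-invariant.

The bundle $E_\rho$ is the fiber product of two copies of the nontrivial $S^2$-bundle over $S^2$. The classes $u_1,v_1$ are dual to the preimages of the two north pole sections. Hence $u_1^2=\pm u_1t$, where $t$ is pulled back from a generator of $H^2(S^2)$. Therefore $\chi(\rho)=\langle u_1v_1t,[E_\rho]\rangle=1$.
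\end{proof}

For $\gamma\in\Pi$, let $e$ be the Euler class of the vertical tangent bundle of $E_\gamma$. Regard $c$ as a class in $H^2(E_\gamma;H)$, and put
\[
\epsilon(\gamma)=\langle e\cup c,[E_\gamma]\rangle\in H .
\]

\begin{construction}[Sweeping loops]\label{Con: sweep}
Represent $a\in H$ by a smooth map $a:S^2\to\operatorname{int}X_0$. Write $a^*TX\cong\lambda\oplus\BR^2$ with $\lambda$ an oriented plane bundle, and let $U\to S^2$ be the sphere bundle of $\lambda\oplus\BR$. Then $U\times S^2$ is an $S^2\times S^2$-bundle over $S^2$, and its vertical tangent bundle along the section $(s,s)$ is $a^*TX$. Form its fiberwise connected sum with the trivial bundle $X\times S^2$, along this section and the graph of $a$. Let $s_a\in\pi_1\mD_1$ be the clutching function of the result.
\end{construction}

\begin{lemma}\label{L: sweep}
We have $rj(s_a)=1$, $\mu(s_a)=0$ and $\epsilon(s_a)=2a$.
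\end{lemma}
\begin{proof}
The spheres $R_1=\{n\}\times S^2$ form a trivialized subbundle. So the clutching function can be chosen to fix $R_1$ pointwise, and $rj(s_a)=1$.

On the summand $U\times S^2$, the class $c$ is pulled back from the class in $H^2(S^2;H)$ given by $a$. So it extends over $U\times D^3$. The fiberwise boundary connected sum with $U\times D^3$ is then a $\Bst$-bordism from $X\times S^2$ to $E_{s_a}$. Hence $\mu(s_a)=0$.

Finally $e\cup c$ vanishes on $X\times S^2$, and the connected sum raises the Euler characteristic of the fiber by 2, in a region where $c$ is pulled back from $a$. So $\epsilon(s_a)=2a$.
\end{proof}

\subsection{Coinvariants.}
Let $\mK_k\subset\mD_k$ be the subgroup that acts as the identity on the summand $H\subset H_2(X_k)$, and let $Y=\hocolim B\mK_k$. By Theorem \ref{T: stable mcg},
\[
\pi_1Y=\Or,\qquad\pi_2Y=\Pi .
\]
Since $H^1(X_k,\partial X_k)=0$ with any coefficients, the space of $\theta$-structures on $X_k$ that are fixed on the boundary is homotopy discrete. Its components are the homomorphisms $c:H_2(X_k)\to H$ with $w\circ c=w_2$. The orthogonal projection to $H$ gives a 2-connected map $X_k\to B$, and its stabilizer is $\mK_k$. So $B\mK_k$ is a component of the moduli space of $\theta$-manifolds with 2-connected structure map. The theorem of Galatius and Randal-Williams \cite[Theorem 1.5]{GRW}, which holds in every positive even dimension, therefore says that the Pontryagin--Thom map
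\begin{equation}\label{E: GRW}
Y\longrightarrow\Omega^\infty_0MT\theta
\end{equation}
is acyclic. Here $MT\theta$ is the Thom spectrum of minus the 4-plane bundle classified by $\theta$.

Let $\widetilde Y$ be the cover of $Y$ with fundamental group $\EO$. By \eqref{E: GRW} it has the homology of the universal cover of $\Omega_0^\infty MT\theta$. In particular $H_2(\widetilde Y)=\pi_2MT\theta$. The Serre spectral sequence of $\widetilde Y\to B\EO$ gives an exact sequence
\begin{equation}\label{E: Hopf}
H_3(\widetilde Y)\to H_3(\EO)\to\Pi_\EO\to\pi_2MT\theta\to H_2(\EO)\to0 .
\end{equation}
It is natural for the inclusions $N_k\subset X_k$, which compare the case of $S^4$ with that of $X$. We mark the objects belonging to $S^4$ by a subscript $\circ$, so that $B_\circ=B\mathrm{Spin}(4)$.

We need one computation from hermitian K-theory. The homotopy groups of the plus construction $B\Or^+$ are the quadratic Grothendieck--Witt groups of $\BZ$, and
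\begin{equation}\label{E: GW}
\pi_3(B\Or^+)\cong\BZ/24
\end{equation}
by \cite[Theorem 3 and \S3.2]{CDH}.

\begin{lemma}\label{L: sphere}
The map $\pi_2MT\theta_\circ\to H_2(\EO)$ is an isomorphism, and $(\Pi_\circ)_\EO$ is the group of order two generated by $\rho$.
\end{lemma}
\begin{proof}
Since $B\mathrm{Spin}(4)\simeq\mathbb HP^\infty\times\mathbb HP^\infty$, the spectrum $MT\theta_\circ$ has one cell of dimension $-4$, two cells of dimension $0$, and no others below dimension $4$. Each 0-cell is attached by a generator $\nu$ of $\pi_3^s$, and $\pi_6^s$ is generated by $\nu^2$. So $\pi_2MT\theta_\circ$ injects into $\pi_2^s\oplus\pi_2^s$ and has order at most four.

On the other hand, $H_2(\EO)=\pi_2(B\Or^+)$. Splitting a real form into its positive and negative parts gives an infinite loop map $B\Or^+\to BO\times BO$. The isometries of $H_1$ show that it is onto on $\pi_1$. Multiplying by $\eta$ shows that it is onto on $\pi_2\cong(\BZ/2)^2$. So $H_2(\EO)$ has order at least four, and the surjection in \eqref{E: Hopf} is an isomorphism.

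It follows that $(\Pi_\circ)_\EO$ is the cokernel of $H_3(\widetilde Y_\circ)\to H_3(\EO)$. The Hurewicz map $\pi_3\to H_3$ of a simply connected space is onto, so this is a quotient of the cokernel of $\pi_3(Y_\circ^+)\to\pi_3(B\Or^+)$.

Taking the connected sum with $S^2\times S^2$ at each point of a configuration maps the space of $k$ unordered points in $\BR^4$ to $B\Diff_\partial(N_k)$. By \cite{Se}, passing to plus constructions gives a map $\Omega_0^4S^4\to Y_\circ^+$. Its composite with $Y_\circ^+\to B\Or^+\to BGL(\BZ)^+$ factors through $B\Sigma_\infty^+=\Omega_0^\infty S^\infty$, by two copies of the permutation representation. Now $\pi_7S^4\to\pi_3^s\cong\BZ/24$ is onto, and the permutation representation injects $\pi_3^s$ into $K_3(\BZ)$ \cite{Qui}. So the image of $\pi_3(Y_\circ^+)$ in $\pi_3(B\Or^+)$ has order at least 12. By \eqref{E: GW}, $(\Pi_\circ)_\EO$ has order at most two, and Lemma \ref{L: chi} finishes the proof.
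\end{proof}

\begin{proposition}\label{P: kernel}
For every $X$, each element of the kernel of $\mu:\Pi_\EO\to\Omega_6$ has the form $m\rho\pm s_a$, with $m\in\BZ$ and $a\in H$.
\end{proposition}
\begin{proof}
Let $M$ be the Thom spectrum over $\Bst$, shifted so that its bottom cell has dimension $-4$. Then $\pi_2M=\Omega_6$, and $\mu$ is the composite $\Pi_\EO\to\pi_2MT\theta\to\pi_2M$. Let $Z$ be the cofiber of
\[
MT\theta/MT\theta_\circ\longrightarrow M/M_\circ .
\]
The fiber of $B\to\Bst$ is $SO/SO(4)$. It is 3-connected, and its $H_4$ is infinite cyclic, generated by $S^4=SO(5)/SO(4)$. The pair $(\Bst,\Bst_\circ)$ is 1-connected with $H_2=H$. By the Thom isomorphism and the relative Serre spectral sequence, $Z$ is 2-connected and $\pi_3Z=H_3Z=H$. So there is an exact sequence
\[
H\xrightarrow{\ \partial\ }\pi_2(MT\theta/MT\theta_\circ)\longrightarrow\pi_2(M/M_\circ).
\]

The invariant $\epsilon$ factors through the middle group, where it is evaluation of $e\cup c\in H^6(B,B_\circ;H)$ on the Hurewicz image. The Hurewicz image of $\partial a$ is represented by an $S^4$-bundle over a relative 2-cell representing $a$. The Euler class takes the value $\pm2$ on the fiber. Hence $\epsilon(\partial a)=\pm2a$. As $H$ is torsion free, $\epsilon$ is injective on the image of $\partial$.

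Now let $z\in\Pi_\EO$ with $\mu(z)=0$. Its image in $\pi_2(MT\theta/MT\theta_\circ)$ is $\partial a$ for some $a$. By Lemma \ref{L: sweep}, the image of $s_a$ also lies in the image of $\partial$, and $\epsilon(s_a)=2a$. So for one choice of sign, $z'=z\mp s_a$ maps to zero in $\pi_2(MT\theta/MT\theta_\circ)$. The image of $z'$ in $\pi_2MT\theta$ therefore comes from $\pi_2MT\theta_\circ$. It maps to zero in $H_2(\EO)$ by \eqref{E: Hopf}, so it is zero by Lemma \ref{L: sphere}. Thus $z'$ comes from $H_3(\EO)$. By naturality, the map $H_3(\EO)\to\Pi_\EO$ factors through $(\Pi_\circ)_\EO$, which is generated by $\rho$.
\end{proof}

\section{The presentation.}

\begin{proof}[Proof of Theorem \ref{T: main}]
By Lemma \ref{L: cancel} and Corollary \ref{C: sound}, the surjection $\Phi$ factors through $Q$. It remains to show that a loop $\alpha\in\Lambda_k$ with $\Phi(\alpha)=1$ is trivial in $Q$.

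By Lemma \ref{L: adapted}, $\alpha=r[\varphi]$ for an adapted isotopy $\varphi$. By Lemma \ref{L: puncture}, $F_\varphi$ is isotopic to the identity in $\mP(X_0)$. In particular its end $\varphi_1$ is isotopic to the identity in $\mD_0$. Appending this isotopy to $\varphi$ does not change its class in $L_k$. So $\alpha=rj(\gamma)$ for some $\gamma\in\pi_1\mD_k$.

Now $F_\gamma\in\Diff_\partial(X_0\times I)$ is trivial in $\pi_0\mP(X_0)$. Consider the fibration
\[
\Diff_\partial(X_0\times I)\to\mP(X_0)\to\mD_0 .
\]
Its exact sequence shows that $F_\gamma$ is isotopic, relative to the boundary, to the track of a loop $\gamma_0\in\pi_1\mD_0$. This track is $F_{\gamma_0}$, and $j(\gamma_0)=1$. Replacing $\gamma$ by $\gamma-\gamma_0$, we may therefore assume that $F_\gamma$ is isotopic to the identity relative to the boundary. Then $\mu(\gamma)=0$ by Lemma \ref{L: Kreck}.

By Proposition \ref{P: kernel}, in $\Pi$ we can write
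\[
\gamma=m\rho\pm s_a+\sum_i(g_i\cdot\gamma_i-\gamma_i),\qquad g_i\in\EO,\quad\gamma_i\in\Pi .
\]
Apply the homomorphism $\Psi j:\Pi\to Q$. It kills $\rho$ by Construction \ref{Con: rho}, it kills $s_a$ by Lemma \ref{L: sweep}, and it kills each term of the sum by Proposition \ref{P: invariance}. So the class $\Psi j(\gamma)$ of $\alpha$ in $Q$ is trivial.

Finally, we have shown that $\ker\Phi\subset rj(\Pi)$. For a loop $\gamma$ and an adapted isotopy $\varphi$, the loops $t\mapsto\varphi_{ut}\gamma_t\varphi_{ut}^{-1}$, with $u\in[0,1]$, give a homotopy from $\gamma$ to $\varphi\gamma\varphi^{-1}$. Hence $j(\Pi)$ is central in $L$. Since $r$ is onto, $\ker\Phi$ is central in $\Lambda$.
\end{proof}

\begin{thebibliography}{GGHKP}

\bibitem[BG]{BG} R. Budney and D. Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem[CDH+]{CDH} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle, \emph{Hermitian K-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}, arXiv:2009.07225.

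\bibitem[Ce]{Ce} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).

\bibitem[Ga1]{Ga1} D. Gabai, \emph{The 4-dimensional light bulb theorem}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Ga2]{Ga2} D. Gabai, \emph{3-spheres in the 4-sphere and pseudo-isotopies of $S^1\times S^3$}, arXiv:2212.02004.

\bibitem[GGH]{GGH} D. Gabai, D. Gay and D. Hartman, \emph{Pseudo-isotopy and diffeomorphisms of the 4-sphere I: loops of spheres}, arXiv:2505.12088.

\bibitem[GGHKP]{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem[GH]{GH} D. Gabai and D. Hartman, \emph{Sliding 2-handles over 3-handles and the barbell diffeomorphism}, arXiv:2611.14771.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).

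\bibitem[Gay]{Gay} D. Gay, \emph{Diffeomorphisms of the 4-sphere, Cerf theory and Montesinos twins}, arXiv:2102.12890.

\bibitem[HO]{HO} A. Hahn and O. T. O'Meara, \emph{The classical groups and K-theory}, Springer, 1989.

\bibitem[HW]{HW} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque 6 (1973).

\bibitem[KPT]{KPT} S. Kang, J. Park and M. Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the 4-sphere}, arXiv:2611.37808.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. 77 (1963).

\bibitem[KK]{KK} M. Krannich and A. Kupers, \emph{On Torelli groups and Dehn twists of smooth 4-manifolds}, arXiv:2105.08904.

\bibitem[Kr1]{Kr1} M. Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. 763 (1979).

\bibitem[Kr2]{Kr2} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).

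\bibitem[Ku]{Ku} A. Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019).

\bibitem[KRW]{KRW} A. Kupers and O. Randal-Williams, \emph{Framings of $W_{g,1}$}, arXiv:2007.00532.

\bibitem[OP]{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, arXiv:2207.05986.

\bibitem[Qui]{Qui} D. Quillen, \emph{Letter from Quillen to Milnor on $\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\BZ)$}, Lecture Notes in Math. 551 (1976).

\bibitem[Qu]{Qu} F. Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. 24 (1986).

\bibitem[Ru]{Ru} D. Ruberman, \emph{An obstruction to smooth isotopy in dimension 4}, Math. Res. Lett. 5 (1998).

\bibitem[Se]{Se} G. Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. 21 (1973).

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39 (1964).

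\end{thebibliography}

\end{document}
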